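\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cat}[1]{\operatorname{cat}(#1)}
\newcommand{\Qcat}[1]{\operatorname{Qcat}(#1)}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\real}{\mathbb{R}}
\newcommand{\integral}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ME}{\mathbb{E}}
\newcommand{\PS}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\title[A logarithmic law for L-S category]{A logarithmic law for
Lusternik-Schnirelmann category and normal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $f : M \to N$ be a normal map of degree one between closed connected oriented $n$-manifolds.
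Rudyak's conjecture $\cat{N} \leq \cat{M}$ has been proved for such a map in a stable range of dimensions.
We show, with no restriction on dimension or connectivity, that $\cat{N} \leq \cat{M}{\cdot}\lceil\log_2(n{+}1)\rceil$.
The logarithm is necessary: there are stably parallelizable examples with $\cat{M}=2$ and $\cat{N} \geq (1{-}o(1))\log_2 n$.
Both facts come from a comparison of L-S category with its fibrewise stabilisation $\operatorname{Qcat}$.
In particular, the largest L-S category of a $d$-dimensional complex with $\operatorname{Qcat}=1$ is $\log_2 d + O(\log\log d)$.
The lower estimate is obtained from a coincidence argument of Borsuk-Ulam type in Morava $E$-theory.
\end{abstract}
\maketitle

\section*{Introduction}

For a connected CW complex $X$, we write $\cat{X} \leq m$ if $X$ is a union of $m{+}1$ open sets whose inclusions are null-homotopic.
The number $\cat{X}$ is the Lusternik-Schnirelmann (L-S) category of $X$.
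Let $G_m(X) \to X$ be the $(m{+}1)$-fold fibrewise join of the path fibration, so that $G_0(X) \simeq \ast$ and $G_1(X) \simeq \Sigma\Omega X$.
By a theorem of Ganea and Schwarz, $\cat{X} \leq m$ if and only if $G_m(X) \to X$ has a section (see \cite{CLOT}).

A more accessible invariant is obtained by asking only for a stable section.
We use parametrized spectra over $X$, that is, homotopy coherent diagrams of spectra indexed by $X$ (see \cite{MS}).
A map $p : E \to X$ with homotopy fibres $E_x$ determines a parametrized spectrum $\Sph[E]$ with fibres $\Sigma^{\infty}(E_x)_+$, together with an augmentation $\varepsilon : \Sph[E] \to \Sph_X$ to the constant sphere spectrum.

\begin{defn}[cf.\ Scheerer-Stanley-Tanr\'e \cite{SST}]
\begin{enumerate}
\item
The map $p$ is stably split if $\varepsilon$ has a right homotopy inverse.
\item
$\Qcat{X} = \min\{\,q \geq 0 \mid \text{$G_q(X) \to X$ is stably split}\,\}$.
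\end{enumerate}
\end{defn}

This is the invariant defined in \cite{SST} by applying a base point free version of $\Omega^{\infty}\Sigma^{\infty}$ to the fibres of $G_q(X)$.
It satisfies $\Qcat{X} \leq \cat{X}$.
The two can differ because Hopf invariants can vanish after suspension, as they do in Iwase's counter-examples \cite{Iwase} to the Ganea conjecture.

The size of this difference matters in two geometric problems.
Rudyak \cite{Rudyak} conjectured that $\cat{N} \leq \cat{M}$ for every map $f : M \to N$ of degree one between closed manifolds.
The results of Rudyak and of Dranishnikov-Scott \cite{DS} concern \emph{normal} maps, for which $TM \oplus f^{\ast}\xi$ is stably trivial for some vector bundle $\xi$ over $N$.
For instance, $f$ is normal whenever $M$ is stably parallelizable.
Secondly, Arnold's conjecture for cotangent bundles predicts at least $\cat{M}{+}1$ intersection points of the zero section of $T^{\ast}M$ with a Hamiltonian image.
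Moyaux-Vandembroucq \cite{MV} obtained $\Qcat{M}{+}1$ such points.

In this paper, we determine the order of growth of the following two functions for each fixed $q$.

\begin{defn}
\begin{enumerate}
\item
$c(q,d)$ is the largest value of $\cat{X}$ among connected CW complexes $X$ with $\dim X \leq d$ and $\Qcat{X} \leq q$.
\item
$\rho(q,n)$ is the largest value of $\cat{N}$ among normal maps $M \to N$ of degree one between closed $n$-manifolds with $\cat{M} \leq q$.
\end{enumerate}
\end{defn}

\section{Main results}\label{sect:main}

All closed manifolds below are smooth, connected and of positive dimension, and they are oriented whenever a degree is mentioned.
The $a$-skeleton of $X$ is written $X^{(a)}$.
A map is $a$-connected if its homotopy fibres are $(a{-}1)$-connected, where $(-1)$-connected means non-empty.
The earlier comparison theorems hold in a stable range:

\begin{thm}[\cite{SST,Rudyak,DS}]\label{thm:known}
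Let $s \geq 1$.
\begin{enumerate}
\item
If $X$ is $(s{-}1)$-connected and $\dim X \leq 2s\cat{X}-3$, then $\Qcat{X}=\cat{X}$.
\item
If $M \to N$ is a normal map of degree one, $N$ is $(s{-}1)$-connected and $\dim N \leq 2s\cat{N}-3$, then $\cat{N} \leq \cat{M}$.
\end{enumerate}
\end{thm}

Part (1) follows from the Freudenthal theorem (cf.\ \cite{SST}).
Part (2) is the main theorem of \cite{DS}.
It extends a theorem of \cite{Rudyak} on stably parallelizable manifolds.
For fixed $q$, these results bound $c(q,d)$ and $\rho(q,n)$ by about half of the dimension.
Our first theorem replaces this with a logarithm.

\begin{thm}\label{thm:upper}
Let $X$ be an $(s{-}1)$-connected CW complex of dimension $d$ with $\Qcat{X} \leq q$, where $q, s \geq 1$.
Then $\cat{X} \leq qr$ for every integer $r \geq 0$ such that
\[
d \leq 2^r((2q{+}1)s-2)-2qs+1.
\]
In particular,
\[
\cat{X} \leq q\left\lceil \log_2\Bigl(1+\frac{d}{2q-1}\Bigr)\right\rceil \leq q\lceil\log_2(d{+}1)\rceil.
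\]
\end{thm}

\begin{rem}
For $r=1$ the condition reads $d \leq 2s(q{+}1)-3$, which is the range of Theorem \ref{thm:known}.
\end{rem}

For $q=1$, the estimate is asymptotically exact:

\begin{thm}\label{thm:lower}
For each $j \geq 1$, there is a simply connected finite complex $Y$ with
\[
\Qcat{Y}=1, \qquad \cat{Y} \geq j, \qquad \dim Y < 34\,j^3\,2^j.
\]
Hence, for $q \geq 1$ and $d \geq 2$,
\[
\log_2 d-3\log_2\log_2 d-7 \ \leq\ c(q,d) \ \leq\ q\lceil\log_2(d{+}1)\rceil.
\]
\end{thm}

From these two theorems we deduce that Rudyak's conjecture is false for normal maps, and that its failure has exactly logarithmic order.

\begin{thm}\label{thm:normal}
\begin{enumerate}
\item
A normal map $M \to N$ of degree one between closed $n$-manifolds satisfies $\Qcat{N} \leq \Qcat{M}$ and
\[
\cat{N} \leq \cat{M}{\cdot}\lceil\log_2(n{+}1)\rceil.
\]
\item
For $j \geq 1$ and $n \geq 68\,j^3\,2^j$, there is a map $M \to N$ of degree one between closed, simply connected, stably parallelizable $n$-manifolds with $\cat{M}=2$ and $\cat{N} \geq j$.
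\end{enumerate}
Hence, for $q \geq 2$ and $n \geq 2$,
\[
\log_2 n-3\log_2\log_2 n-8 \ \leq\ \rho(q,n) \ \leq\ q\lceil\log_2(n{+}1)\rceil.
\]
\end{thm}

For $q \geq 2$, we do not determine the leading coefficients of $c(q,d)$ and $\rho(q,n)$.
Theorem \ref{thm:upper} and the bound $\Qcat{M}{+}1$ of \cite{MV} also give the L-S form of Arnold's conjecture up to a logarithmic factor.

\begin{cor}
Let $M$ be a closed $n$-manifold and $\psi$ a compactly supported Hamiltonian diffeomorphism of $T^{\ast}M$.
Then $\psi(M) \cap M$ has at least $1+\cat{M}/\lceil\log_2(n{+}1)\rceil$ points.
\end{cor}

\section{Proof of Theorem \ref{thm:upper}}\label{sect:upper}

We first collect some standard properties of stable sections (cf.\ Crabb-James \cite{CJ} and Klein-Williams \cite{KW}).
For a parametrized spectrum $\PS$ over $X$, let $H_{\ast}(X;\PS)$ denote the homotopy groups of its homotopy colimit.
For a map $p : E \to X$, the left adjoint of the pull-back $p^{\ast}$ is denoted by $p_!$, so that $\Sph[E]=p_!\Sph_E$.

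\begin{lem}\label{lem:split}
Composites and finite products of stably split maps are stably split.
Moreover, a stably split map $p : E \to X$ has the following properties.
\begin{enumerate}
\item\label{it:factor}
If $p$ factors up to homotopy through $p' : E' \to X$, then $p'$ is stably split.
\item\label{it:onto}
$p_{\ast} : H_{\ast}(E;p^{\ast}\PS) \to H_{\ast}(X;\PS)$ is surjective for every $\PS$.
\item\label{it:skeleton}
If $\dim X \leq D$ and $E' \to E$ is $D$-connected, then $E' \to X$ is stably split.
\item\label{it:range}
If the homotopy fibres of $p$ are $c$-connected with $c \geq 0$, then $p$ has a homotopy section over $X^{(2c+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a composite $E' \to E \to X$, we apply $p_!$ to a splitting over $E$ and compose with a splitting over $X$.
For a product, we take the external smash product of the splittings.

In (\ref{it:factor}), the augmentation of $\Sph[E]$ factors through that of $\Sph[E']$.
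Assertion (\ref{it:onto}) follows from the projection formula $p_!p^{\ast}\PS \simeq \Sph[E] \wedge \PS$.
In (\ref{it:skeleton}), the map $\Sph[E'] \to \Sph[E]$ is $D$-connected on each fibre, so that a section of $\Sph[E]$ over $X$ lifts to $\Sph[E']$.

To prove (\ref{it:range}), let $Q_1(F)$ be the homotopy fibre of $\Omega^{\infty}\Sigma^{\infty}F_+ \to \Omega^{\infty}\Sigma^{\infty}S^0$ over $1$.
A splitting of $\varepsilon$ amounts to a section of the fibration with fibres $Q_1(E_x)$.
A choice of base point in $F$ identifies the natural map $F \to Q_1(F)$ with $F \to \Omega^{\infty}\Sigma^{\infty}F$.
If $F$ is $c$-connected, this map is $(2c{+}1)$-connected by the Freudenthal theorem.
Thus the section lifts to $E$ over $X^{(2c+1)}$.
\end{proof}

Let $X$, $q$ and $s$ be as in Theorem \ref{thm:upper}.
We take a $0$-cell as the base point and abbreviate $G_m(X)$ to $G_m$.
The theorem is a consequence of the following doubling property.

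\begin{lem}\label{lem:double}
If $G_m \to X$ has a section over $X^{(a)}$ with $a \geq 0$, then $G_{m+q} \to X$ has a section over $X^{(2a+2qs-1)}$.
\end{lem}

Indeed, $G_0$ has a section over $X^{(s-1)}$, since $X$ is $(s{-}1)$-connected.
By Lemma \ref{lem:double}, $G_{qr}$ has a section over $X^{(a_r)}$, where $a_0=s-1$ and $a_{r+1}=2a_r+2qs-1$.
The solution of this recursion is
\[
a_r=2^r((2q{+}1)s-2)-2qs+1,
\]
which gives the first assertion.
Taking $s=1$, we have $a_r=(2q{-}1)(2^r{-}1)$, which gives the second.
So it remains to prove the lemma.

\begin{proof}[Proof of Lemma \ref{lem:double}]
Let $\Phi \to X$ be the fibration associated with the inclusion $X^{(a)} \subset X$.
Its fibres are $(a{-}1)$-connected.
The base point and the given section yield maps $G_0 \to \Phi \to G_m$ over $X$.
Taking fibrewise joins with $G_{q-1}$, we obtain maps over $X$
\[
G_q = G_0 \ast_X G_{q-1} \longrightarrow \Phi \ast_X G_{q-1} \longrightarrow G_m \ast_X G_{q-1} = G_{m+q}.
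\]
Since $G_q \to X$ is stably split, so is the middle term, by Lemma \ref{lem:split} (\ref{it:factor}).

The fibre of $G_{q-1}$ is the $q$-fold join of $\Omega X$, and is $(qs{-}2)$-connected.
Hence the fibre of the middle term is $c$-connected for
\[
c=(a{-}1)+(qs{-}2)+2=a+qs-1 \geq 0.
\]
By Lemma \ref{lem:split} (\ref{it:range}), the middle term has a section over $X^{(2c+1)}$, and therefore so does $G_{m+q}$.
\end{proof}

Theorem \ref{thm:upper} is now proved.

\section{Euler classes in Morava $E$-theory}\label{sect:euler}

Until the end of Section \ref{sect:lower}, we fix $j \geq 1$ and put
\[
m=(4j{+}1)(2j{+}1), \qquad k=(2j{+}m)(2^j{-}1), \qquad \Pi=(\RP^{2k+1})^j.
\]
Let $\gamma_i$ be the canonical real line bundle of the $i$-th factor of $\Pi$.
The letter $\chi$ always denotes one of the $2^j{-}1$ non-empty subsets of $\{1,\dots,j\}$, and $\gamma_{\chi}=\bigotimes_{i\in\chi}\gamma_i$.
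We need to show that a certain multiple of an Euler class on $\Pi$ is non-zero.
Calculations of this kind, for two factors and at height two, appear in Davis \cite{Davis}.

Let $\ME$ be the Morava $E$-theory of height $j{+}1$ with residue field $\overline{\mathbb F}_2$.
It is an even periodic $E_{\infty}$-ring spectrum \cite{GH}, with $\ME_0=W(\overline{\mathbb F}_2)[[u_1,\dots,u_j]]$.
We choose a complex orientation, and use periodicity to place Euler classes in degree $0$.
The $2$-series of the formal group law $F$ is written as
\[
[2](t)=2t+vt^2+\cdots, \qquad v \in \ME_0.
\]
Let $x_{\chi} \in \ME^0(\Pi)$ be the Euler class of $\gamma_{\chi}\otimes\mathbb{C}$.
Let $x \in \tilde{\ME}^0(\RP^2)$ be the Euler class of the complexified canonical line bundle.

\begin{prop}\label{prop:euler}
The external product
\[
\underbrace{vx \times \cdots \times vx}_{j} \times \prod_{\chi}x_{\chi}^{m}
\]
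is non-zero in $\tilde{\ME}^0((\RP^2)^{\wedge j}\wedge\Pi_+)$.
\end{prop}

Let $A$ be the function spectrum from $(\CP^{\infty})^j_+$ to $\ME$.
It is an even periodic $E_{\infty}$-ring spectrum, and $\pi_0A=\ME_0[[x_1,\dots,x_j]]$ is a regular local ring of dimension $2j{+}1$.
For $z \in \pi_0A$, we denote by $A/z$ the cofibre of $z : A \to A$.
We also write $x_{\chi} \in \pi_0A$ for the $F$-sum of the $x_i$ with $i \in \chi$, and put
\[
y=v^j\prod_{\chi}x_{\chi}^m \in \pi_0A.
\]

\begin{lem}\label{lem:ideal}
There is an ideal $J \subset \pi_0A$, generated by a regular sequence, which contains $2$, $x_i^{k+1}$ and $[2](x_i)$ for all $i$, but does not contain $y$.
\end{lem}

\begin{proof}
We use Drinfeld's theorem on level structures (\cite[Proposition 4.3]{Drinfeld}; see also \cite{Strickland}).
It provides a regular local ring $R$, finite and flat over $\ME_0$, and a homomorphism $\phi$ from $(\integral/2)^{j+1}$ to the maximal ideal of $R$ with group law $F$.
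They have two properties.
First, the images $\xi_1,\dots,\xi_{j+1}$ of the standard basis form a regular system of parameters of $R$.
Second, $[2](t)$ is a unit multiple of $\prod_{a}(t-\phi(a))$ in $R[[t]]$, where $a$ runs over $(\integral/2)^{j+1}$.

The ring $\bar{R}=R/(\xi_{j+1})$ is regular of dimension $j$, with maximal ideal $\mm=(\xi_1,\dots,\xi_j)$.
Let $\xi_{\chi}$ be the $F$-sum of the $\xi_i$ with $i \in \chi$.
It is congruent to $\sum_{i\in\chi}\xi_i$ modulo $\mm^2$, and so lies in $\mm \setminus \mm^2$.
In $\bar{R}[[t]]$ we have
\[
[2](t)=(\text{unit})\cdot t^2\prod_{\chi}(t-\xi_{\chi})^2.
\]
The coefficients of $t$ and $t^2$ show that $2=0$ and $v=(\text{unit})\cdot\prod_{\chi}\xi_{\chi}^2$ in $\bar{R}$.

Let $\theta : \pi_0A \to \bar{R}$ be the continuous $\ME_0$-algebra map with $\theta(x_i)=\xi_i$.
Both rings are complete with residue field $\overline{\mathbb F}_2$, and the $\xi_i$ generate $\mm$, so $\theta$ is surjective.
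Both rings are regular, so $\ker\theta$ is generated by a regular sequence $w_1,\dots,w_{j+1}$.
This kernel contains $2$ and all the $[2](x_i)$.
Then $w_1,\dots,w_{j+1},x_1^{k+1},\dots,x_j^{k+1}$ is a regular sequence, and we let $J$ be the ideal which it generates.

We have $\theta(J) \subset \mm^{k+1}$.
On the other hand, $\theta(y)$ is a unit multiple of $\prod_{\chi}\xi_{\chi}^{2j+m}$, a product of exactly $k$ elements of $\mm\setminus\mm^2$.
The associated graded ring of $\bar{R}$ is a domain, so $\theta(y) \notin \mm^{k+1}$.
Thus $y \notin J$.
\end{proof}

The next lemma allows us to use $J$ without computing a K\"unneth spectral sequence.
Its first step is the usual argument for quotients of even ring spectra (see \cite[Chapter V]{EKMM}).

\begin{lem}\label{lem:koszul}
For any $z_1,\dots,z_l \in J$, the element $y$ has non-zero image in $\pi_0(A/z_1\wedge_A\cdots\wedge_AA/z_l)$.
\end{lem}

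\begin{proof}
Let $w$ be a non-zero element of the domain $\pi_0A$, so that $\pi_1(A/w)=0$.
Multiplication by $w$ on $A/w$ is null on $A$, and hence factors through an $A$-module map $\Sigma A \to A/w$.
It is therefore null.

Let $A/J$ be the smash product over $A$ of the modules $A/w$, where $w$ runs over the regular sequence generating $J$.
Then $\pi_0(A/J)=(\pi_0A)/J$.
By the first paragraph, every element of $J$ acts null-homotopically on $A/J$, and hence on its smash product with any $A$-module.
By induction on $l$, the natural map
\[
A/J \longrightarrow A/J\wedge_AA/z_1\wedge_A\cdots\wedge_AA/z_l
\]
has a left homotopy inverse.
As $y \notin J$, the image of $y$ in the target is non-zero.
The map from $A$ to this target factors through $A/z_1\wedge_A\cdots\wedge_AA/z_l$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
Let $\ell$ be the canonical complex line bundle over $\CP^{\infty}$.
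Up to homotopy, $\CP^k$ is the sphere bundle of $(k{+}1)\ell$, and $\RP^{2k+1}$ is the circle bundle of $\ell^{\otimes2}$ over $\CP^k$.
The pull-back of $\ell$ to $\RP^{2k+1}$ is the complexified canonical line bundle.
Thus $2j$ successive Gysin cofibre sequences identify the function spectrum from $\Pi_+$ to $\ME$, as an $A$-module under $A$, with the smash product over $A$ of the modules $A/x_i^{k+1}$ and $A/[2](x_i)$, $1 \leq i \leq j$.

The class $x$ is the pull-back of a generator of $\tilde{\ME}^0(S^2)$ by the pinch map $\RP^2 \to S^2=\CP^1$.
Up to suspension, the dual of the pinch map is the inclusion of the bottom cell of the mod $2$ Moore spectrum.
So each factor $\RP^2$ contributes one more factor $A/2$.
The class in the proposition is therefore, up to a unit, the image of $y$ in $\pi_0(A/z_1\wedge_A\cdots\wedge_AA/z_{3j})$.
Here the $z$'s are the $x_i^{k+1}$, the $[2](x_i)$ and $j$ copies of $2$.
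This image is non-zero by Lemmas \ref{lem:ideal} and \ref{lem:koszul}.
\end{proof}

\section{Smash powers of a stably trivial map}\label{sect:smash}

Let $P=(D^3\times S^{2k+1})/((a,b)\sim(-a,-b))$.
The map
\[
P \to \RP^{2k+4}, \qquad [a,b] \mapsto [\,a:\sqrt{1-|a|^2}\,b\,],
\]
identifies $P/\partial P$ with $T=\RP^{2k+4}/\RP^2$.
Let $C=D^3/\{\pm1\}$, which is the cone on $\RP^2$.
The projection $[a,b] \mapsto [a]$ from $P$ to $C$ induces a map
\[
\delta : T \longrightarrow C/\RP^2 \simeq \Sigma\RP^2.
\]
The two maps $(P,\partial P) \to (\RP^{2k+4},\RP^2)$ and $(P,\partial P) \to (C,\RP^2)$ agree on $\partial P$.
By naturality, $\delta$ is the connecting map of the cofibre sequence $\RP^2 \to \RP^{2k+4} \to T$.
We take $C/\RP^2$ as our model of $\Sigma\RP^2$.

Let $\lambda$ be the Kahn-Priddy class in the reduced stable cohomotopy of $\RP^{\infty}$.
That is, $\lambda=\operatorname{tr}(1)-2$, where $\operatorname{tr}$ is the transfer of the double covering.
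By the Freudenthal theorem, $\lambda|_{\RP^2}$ is represented by a map $\varphi : \Sigma^3\RP^2 \to S^3$.
We define
\[
g=\Sigma\varphi : \Sigma^4\RP^2 \to S^4, \qquad X=\Sigma^3T, \qquad f=g\circ\Sigma^3\delta : X \to S^4.
\]
Then $f$ is the suspension of $f'=\varphi\circ\Sigma^2\delta$.
The map $f'$ is stably trivial, because $\lambda|_{\RP^2}$ extends stably over $\RP^{2k+4}$.

By Quillen \cite[Section 4]{Quillen}, the image of $\operatorname{tr}(1)$ in $\ME^0(\RP^{\infty})$ is the power series $[2](t)/t$ evaluated at the Euler class of the complexified canonical line bundle.
Since $x^2=0$ on $\RP^2$, the generator $\iota_4 \in \tilde{\ME}^4(S^4)$ satisfies
\begin{equation}\label{eq:g}
g^{\ast}\iota_4=\Sigma^4(vx).
\end{equation}

\begin{prop}\label{prop:essential}
The map $f^{\wedge j} : X^{\wedge j} \to S^{4j}$ is not null-homotopic.
\end{prop}

With $\RP^{\infty}$ in place of $\RP^{2k+4}$, statements of this kind are usually derived from Miller's theorem \cite{Miller}, which supplies no bound on $k$.
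We use instead a coincidence set, as in the Borsuk-Ulam theorems for elementary abelian groups (see for example \cite{Turygin}).

\begin{proof}
Let $W=(P\times I^3)^j$ and $\Delta=(C\times I^3)^j$.
Let $\partial\Delta \subset \Delta$ consist of the points with at least one coordinate in $\RP^2$ or in $\partial I^3$.
Then
\[
W/\partial W=X^{\wedge j}, \qquad \Delta/\partial\Delta=(\Sigma^4\RP^2)^{\wedge j}.
\]
The group $V=(\integral/2)^j$ acts on $W$, its $i$-th generator $\tau_i$ sending $[a_i,b_i]$ to $[-a_i,b_i]$.
The orbit pair is $(\Delta\times\Pi,\partial\Delta\times\Pi)$.
Regarded as a map on $W$, the map $f^{\wedge j}$ is the $V$-invariant composite
\[
W \longrightarrow \Delta\times\Pi \longrightarrow \Delta \xrightarrow{\ g^{\wedge j}\ } S^{4j}.
\]

Suppose that $H : W\times I \to S^{4j} \subset \real^{4j+1}$ is a null-homotopy of $f^{\wedge j}$ relative to $\partial W$.
We put
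\[
\Lambda=\Delta\times\Pi\times I, \qquad \partial\Lambda=(\partial\Delta\times\Pi\times I)\cup(\Delta\times\Pi\times\partial I).
\]
Let $\Gamma \subset \Lambda=(W\times I)/V$ be the set of orbits on which $H$ is constant.
It is closed and contains $\partial\Lambda$, and $H$ induces a continuous map $\Gamma \to S^{4j}$.
We extend this map to $h : U \to S^{4j}$, where $U$ is an open neighbourhood of $\Gamma$ in $\Lambda$.

Firstly, we show that the class $e=\prod_{\chi}x_{\chi}^m$ vanishes on $O=\Lambda\setminus\Gamma$.
We regard $\chi$ as the character of $V$ with $\chi(\tau_i)=-1$ exactly for $i \in \chi$, and put
\[
H_{\chi}(w,t)=\sum_{\sigma\in V}\chi(\sigma)H(\sigma w,t) \in \real^{4j+1}.
\]
The orbit of $(w,t)$ belongs to $\Gamma$ if and only if $H_{\chi}(w,t)=0$ for all $\chi$.
Consider $H_{\chi}$ as a function on $(D^3\times S^{2k+1}\times I^3)^j\times I$.
Changing the sign of either $a_i$ or $b_i$ multiplies it by $\chi(\tau_i)$.
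In particular, $H_{\chi}\neq0$ implies that $a_i\neq0$ for all $i \in \chi$.

We view $a_i \in \real^3$ as a real polynomial in one variable of degree at most $2$.
Multiplying polynomials, we define
\[
s_{\chi}=H_{\chi}\otimes\prod_{i\in\chi}a_i \ \in\ \real^{4j+1}\otimes\real^{2j+1}=\real^m.
\]
This function is unchanged by $a_i \mapsto -a_i$, and is multiplied by $\chi(\tau_i)$ under $b_i \mapsto -b_i$.
So it is a section of $m\gamma_{\chi}$ over $\Lambda$.
A product of non-zero polynomials is non-zero, so $s_{\chi}\neq0$ wherever $H_{\chi}\neq0$.
Hence $\bigoplus_{\chi}m\gamma_{\chi}$ has a nowhere zero section over $O$.
The Euler class of its complexification is $e$, which therefore comes from $\ME^0(\Lambda,O)$.

Secondly, let $\iota \in \tilde{\ME}^{4j}(S^{4j})$ be the generator, and let $\beta \in \ME^{4j+1}(\Lambda,\partial\Lambda)$ be the coboundary of $(h|_{\partial\Lambda})^{\ast}\iota$.
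The map $h$ is given by $g^{\wedge j}$ on $\Delta\times\Pi\times\{0\}$, and is constant on the rest of $\partial\Lambda$.
So $\beta$ corresponds to $\pm(g^{\wedge j})^{\ast}\iota\times1$ under the $\ME^0(\Pi)$-linear suspension isomorphism
\[
\ME^{4j+1}(\Lambda,\partial\Lambda) \cong \ME^{4j}(\Delta\times\Pi,\partial\Delta\times\Pi).
\]
By naturality of the coboundary, $\beta$ comes from $\ME^{4j+1}(\Lambda,U)$.

It follows that $\beta{\cdot}e$ comes from $\ME^{4j+1}(\Lambda,U\cup O)$, which is zero because $U\cup O=\Lambda$.
Thus $(g^{\wedge j})^{\ast}\iota\times e=0$.
In view of (\ref{eq:g}), this contradicts Proposition \ref{prop:euler}.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sect:lower}

Let $K \to X$ be the pull-back of the path fibration of $S^4$ by $f$.

\begin{lem}\label{lem:K}
The map $K \to X$ is stably split.
\end{lem}

\begin{proof}
The space $X$ is the union of two cones on $X'=\Sigma^2T$.
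The fibration $K$ is trivial over each cone, with fibre $\Omega S^4$.
Its clutching function is multiplication by the adjoint of $f$, namely
\[
X' \xrightarrow{\ f'\ } S^3 \longrightarrow \Omega S^4.
\]
The constant loop gives a section over each cone.
In one of the two trivialisations, these sections restrict on $X'$ to the constant map and to the adjoint of $f$.
Since $f'$ is stably trivial, the restrictions become homotopic in $Q_1(\Omega S^4) \simeq \Omega^{\infty}\Sigma^{\infty}\Omega S^4$.
They therefore glue to a section of the fibration with fibres $Q_1(K_x)$.
\end{proof}

Let $Z=X^j$ and $D=\dim Z+1=j(2k{+}7)+1$.
Since $k=(8j^2{+}8j{+}1)(2^j{-}1)$, we have $2k+7 \leq 34j^22^j-27$, and hence
\begin{equation}\label{eq:D}
D<34\,j^3\,2^j.
\end{equation}
The space $K^j$ is simply connected and of finite type.
We take a CW model of it with finite skeleta, and let $L$ be the $(D{-}1)$-skeleton.
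By Lemmas \ref{lem:K} and \ref{lem:split}, the map $L \to Z$ is stably split.
We make this map cellular and form its mapping cone
\[
Y=Z\cup CL.
\]
This is a $2$-connected finite complex of dimension at most $D$.

We first show that $\cat{Y} \geq j$.
The product map $f^{\times j} : Z \to (S^4)^j$ is null-homotopic on $L$, and so extends to a map $Y \to (S^4)^j$.
If $\cat{Y}<j$, then the reduced diagonal $Y \to Y^{\wedge j}$ is null-homotopic, and hence so is $Y \to (S^4)^j \to S^{4j}$.
By restriction, the composite
\[
X^j \longrightarrow X^{\wedge j} \xrightarrow{\ f^{\wedge j}\ } S^{4j}
\]
is null-homotopic.
Then $f^{\wedge j}$ factors through the connecting map $X^{\wedge j} \to \Sigma\Theta$, where $\Theta \subset X^j$ is the fat wedge.
This connecting map is null-homotopic, because $\Sigma\Theta \to \Sigma X^j$ has a left homotopy inverse.
We have reached a contradiction with Proposition \ref{prop:essential}.

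Next we show that $\Qcat{Y} \leq 1$.
For a fibration $E \to Y$, let $\mathrm{eu}(E)$ be the map from $\Sph_Y$ to the cofibre of $\varepsilon : \Sph[E] \to \Sph_Y$.
It is a cohomology class of $Y$ with coefficients in this cofibre, and it vanishes if and only if $E \to Y$ is stably split.
The augmentation of a fibrewise join is the push-out product of the augmentations, so that
\[
\mathrm{eu}(G_1(Y))=\mathrm{eu}(G_0(Y))\wedge\mathrm{eu}(G_0(Y)).
\]
The class $\mathrm{eu}(G_0(Y))$ vanishes on the cone $CL$.
Since $L \to Y$ is null-homotopic, the stably split map $L \to Z$ factors through $G_0(Y)|_Z$.
By Lemma \ref{lem:split} (\ref{it:factor}), the class also vanishes on $Z$.
Thus it vanishes on each of two open sets covering $Y$, namely the open cone and the complement of its vertex.
Its square is therefore zero, and $G_1(Y) \to Y$ is stably split.

As $Y$ is simply connected and not contractible, its reduced homology is non-zero.
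Lemma \ref{lem:split} (\ref{it:onto}) then excludes $\Qcat{Y}=0$, and so $\Qcat{Y}=1$.

Finally, for $d \geq 2$, let $j$ be the integer part of $\log_2d-3\log_2\log_2d-\log_234$.
If $j \geq 1$, then $34j^32^j \leq d$, so that $c(q,d) \geq j$.
If $j \leq 0$, this inequality is trivial.
Together with Theorem \ref{thm:upper}, this gives the estimates for $c(q,d)$, and Theorem \ref{thm:lower} is proved.

\begin{rem}\label{rem:B}
Let $B$ be the suspension of the $(D{-}1)$-skeleton of a CW model of $\Omega Y$ with finite skeleta.
Then $B$ is a simply connected finite complex with $\dim B \leq D$ and $\cat{B} \leq 1$.
The map $B \to \Sigma\Omega Y \simeq G_1(Y)$ is $D$-connected, so $B \to Y$ is stably split by Lemma \ref{lem:split} (\ref{it:skeleton}).
\end{rem}

\section{Proof of Theorem \ref{thm:normal}}\label{sect:normal}

Part (1) rests on a fibrewise form of the Pontryagin-Thom construction.

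\begin{lem}\label{lem:normal}
A normal map $f : M \to N$ of degree one is stably split.
\end{lem}

\begin{proof}
We may assume that $f$ is smooth.
For large $l$, we embed $M$ in $N\times\real^l$ with first component $f$.
Since $f$ is normal, we may choose $l$ so that the normal bundle is isomorphic to $f^{\ast}\zeta$ for a bundle $\zeta$ of rank $l$ over $N$.
The normal bundle is orientable and $f^{\ast}$ is injective on $H^1(-;\integral/2)$, so $\zeta$ is orientable.
We give $\zeta$ a metric and a metric connection.

A point $(y,u)$ of a tubular neighbourhood of $M$ determines a point $x \in M$ and a vector in $\zeta_{f(x)}$.
Its radial segment projects to a path in $N$ from $f(x)$ to $y$, along which we transport the vector to $\zeta_y$.
Collapsing the complement of the tubular neighbourhood, we obtain maps
\[
S^l \longrightarrow (M_y)_+\wedge S^{\zeta_y}
\]
depending continuously on $y \in N$, where $M_y$ is the homotopy fibre of $f$.

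Let $y$ be a regular value of $f$.
Under the composite $S^l \to S^{\zeta_y}$, the preimage of $0$ is $f^{-1}(y)$.
The local degrees there agree with those of $f$ up to a common sign.
So this composite has degree $\pm1$ for this $y$, and hence for every $y$.
Therefore the composite
\[
\Sigma^l\Sph_N \longrightarrow \Sph[M]\wedge S^{\zeta} \xrightarrow{\ \varepsilon\wedge1\ } \Sph_N\wedge S^{\zeta}
\]
is an equivalence.
Since $S^{\zeta}$ is stably invertible, $\varepsilon$ has a right homotopy inverse.
\end{proof}

Let $q=\Qcat{M}$.
By Lemmas \ref{lem:normal} and \ref{lem:split}, the composite $G_q(M) \to M \to N$ is stably split.
It factors through $G_q(N)$, so $\Qcat{N} \leq q \leq \cat{M}$.
Part (1) now follows from Theorem \ref{thm:upper}.

For part (2), let $B \to Y$ be the stably split map of Remark \ref{rem:B}, and let $n \geq 68j^32^j$.
By (\ref{eq:D}), we have $n \geq 2D+2$.
We replace $B$ and $Y$ with finite simplicial complexes of dimension at most $D$, and embed each of them in $\real^{n+1}$.
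Let $M$ and $N$ be the boundaries of smooth regular neighbourhoods of $B$ and $Y$, respectively.
They are closed stably parallelizable $n$-manifolds.
By general position, the projections
\[
r_M : M \to B, \qquad r_N : N \to Y
\]
are $(n{-}D)$-connected.
So $M$ and $N$ are simply connected, and the projections have homotopy sections $s_M$ and $s_N$, which are $(n{-}D{-}1)$-connected.
In particular $N$ dominates $Y$, and $\cat{N} \geq \cat{Y} \geq j$.
The following two lemmas give the rest of part (2).

\begin{lem}
There is a map $M \to N$ of degree one.
\end{lem}

\begin{proof}
We regard $r_N$ as a fibration with section $s_N$.
Let $\PS$ be the parametrized spectrum over $Y$ formed by the suspension spectra of its pointed fibres $N_y$.
Then $H_{\ast}(Y;\PS)$ is the stable homotopy of the mapping cone $N/Y$ of $s_N$.
Stable framings give fundamental classes $[M] \in \pi^S_n(M_+)$ and $[N] \in \pi^S_n(N_+)$.
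Let $\alpha \in H_n(Y;\PS)$ be the image of $[N]$.

The composite $p : M \to B \to Y$ is stably split, because $r_M$ has a homotopy section.
By Lemma \ref{lem:split} (\ref{it:onto}), the class $\alpha$ lifts to $H_n(M;p^{\ast}\PS)$.
We apply Poincar\'e duality with coefficients in a parametrized spectrum (see \cite[Chapters 18--20]{MS}).
As $M$ is stably framed, it states that $\sigma \mapsto \sigma_{\ast}[M]$ is a bijection from the homotopy classes of maps $\sigma : \Sph_M \to p^{\ast}\PS$ onto $H_n(M;p^{\ast}\PS)$.
Hence there is such a map $\sigma$ with $p_{\ast}\sigma_{\ast}[M]=\alpha$.

The fibres $N_y$ are $(n{-}D{-}1)$-connected, so $N_y \to \Omega^{\infty}\Sigma^{\infty}N_y$ is $(2n{-}2D{-}1)$-connected.
Since $2n-2D-1 \geq n$, the map $\sigma$ comes from a section of $p^{\ast}N \to M$, that is, from a lift $\tilde{p} : M \to N$ of $p$.
By construction, $\tilde{p}_{\ast}[M]$ and $[N]$ have the same image $\alpha$ in $\pi^S_n(N/Y)$.
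The map $H_n(N;\integral) \to H_n(N/Y;\integral)$ is injective, because $\dim Y<n$.
Therefore $\tilde{p}$ has degree one.
\end{proof}

\begin{lem}
$\cat{M}=2$.
\end{lem}

\begin{proof}
We mix two open covers, as in Oprea-Strom \cite{OS}.
Since $\cat{B} \leq 1$, the manifold $M$ is covered by two open sets $U_0$, $U_1$ on which $r_M$ is null-homotopic.

The middle skeleton of a triangulation of $M$ and its dual complex give a second open cover $U'_0$, $U'_1$.
Its members deform onto complexes of dimension at most $n/2 \leq n-D-1$.
So the inclusion of each $U'_b$ factors up to homotopy through $s_M$.
As $r_M\circ s_M \simeq 1$, this inclusion is homotopic to $s_M\circ r_M|_{U'_b}$.
It follows that every $U_a\cap U'_b$ is contractible in $M$.

Partitions of unity for the two covers give a map $M \to [0,1]^2$ such that the preimage of any set of diameter less than $1$ lies in some $U_a\cap U'_b$.
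The square is covered by three open sets, each of which is a finite disjoint union of open sets of diameter less than $1$.
Since $M$ is connected, the three preimages are contractible in $M$.
Thus $\cat{M} \leq 2$.

By Lemma \ref{lem:split} (\ref{it:onto}), the map $M \to B \to Y$ is surjective in homology.
So, with coefficients in some field, $M$ has non-zero cohomology in a degree strictly between $0$ and $n$.
Poincar\'e duality then gives a non-zero cup product of two classes of positive degree, and $\cat{M} \geq 2$.
\end{proof}

The estimates for $\rho(q,n)$ follow from (1) and (2), on taking for $j$ the integer part of $\log_2n-3\log_2\log_2n-\log_268$.
This proves Theorem \ref{thm:normal}.

\end{document}
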